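\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Leb}{Leb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rems}[thm]{Remarks}

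\begin{document}

\title{Equidistribution of every irrational point under\\ stationary products of toral automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(A_n)$ be an ergodic stationary sequence in $GL(d,\ZZ)$ with a finite logarithmic moment. For independent matrices generating a large group, the orbit $A_n\cdots A_1x$ of every irrational point $x\in\TT^d$ is known to be almost surely equidistributed. We prove this without independence, and with no Markov or mixing assumption in its place. For $d=2$ it is enough that the products have positive entropy. In dimension $d$ we require a simple top Lyapunov exponent and an irreducibility condition relative to the past and to the future of the sequence.
\end{abstract}

\section*{Introduction}

A sequence of matrices $A_1,A_2,\dots$ in $GL(d,\ZZ)$ moves a point $x$ of the torus $\TT^d$ along the orbit $A_n\cdots A_1x$. When the sequence is random, the sums $\sum_{n\le N}f(A_n\cdots A_1x)$ can be studied with either variable frozen. Conze, Le Borgne and Roger \cite{CLR} freeze the sequence and choose $x$ at random. They prove a central limit theorem for independent matrices and for stationary sequences of positive $2\times2$ matrices. In the second case they also note that each sequence equidistributes Lebesgue almost every point.

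Here we freeze the point, which is only assumed to be \emph{irrational}: $x\notin\QQ^d/\ZZ^d$. Even the law of large numbers is then a rigidity statement. For independent, identically distributed matrices it comes from the work of Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM} and of Benoist and Quint \cite{BQ1,BQ3}. He and de Saxc\'e \cite{HdS} gave a quantitative theory for semisimple groups. Eskin and Lindenstrauss \cite{EL} and B\'enard and de Saxc\'e \cite{BdS} reduced the moment assumption to a first moment. Prohaska and Sert \cite{PS} treated Markov dependent increments on homogeneous spaces by reduction to the independent case.

For a general stationary sequence no such reduction is available. The orbit is not a Markov chain, there are no large deviation estimates, and the law of the future given the past may be singular with respect to its unconditional law. We show that the conclusion holds nevertheless. Write $\Ent$ for Shannon entropy.

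\begin{thmA}
Let $(A_n)$ be an ergodic stationary sequence in $GL(2,\ZZ)$ such that
\[
\EE\log\|A_1\|<\infty\qquad\text{and}\qquad h:=\lim_n\tfrac1n\Ent(A_n\cdots A_1)>0 .
\]
Let $x\in\TT^2$ be any irrational point. Then, almost surely, for every continuous $f$,
\[
\frac1N\sum_{n=1}^Nf(A_n\cdots A_1x)\longrightarrow\int f\,d\Leb .
\]
\end{thmA}

If the values of the $A_n$ freely generate a semigroup, $h$ is the Kolmogorov--Sinai entropy of the sequence. The theorem then applies to every ergodic measure of positive entropy with a finite logarithmic moment. It fails for a constant sequence.

In dimension $d$, call the sequence \emph{proximal} if its top Lyapunov exponent is simple. Call it \emph{irreducible} if no nonzero vector determined by the past almost surely grows at less than the top rate, and if the same holds for the reversed sequence of transposes (Definition \ref{def:irr}). For independent matrices, these properties follow from the usual proximality and strong irreducibility. For $d=2$, together they are equivalent to $h>0$.

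\begin{thmB}
Let $(A_n)$ be an ergodic stationary sequence in $GL(d,\ZZ)$, $d\ge2$, with $\EE\log\|A_1\|<\infty$. Assume that it is proximal and irreducible. Then, for every irrational $x\in\TT^d$, the orbit $(A_n\cdots A_1x)_{n\ge1}$ is almost surely equidistributed in $\TT^d$.
\end{thmB}

The proof classifies the invariant measures of the skew product whose fibres depend only on the past (Theorem \ref{thm:class}). Non-atomic fibres are Lebesgue. Atoms lie on countably many equivariant finite sets. Such a set is not known to consist of rational points, but we show that it repels every orbit which does not start on it, and that a given irrational point almost surely does not belong to it.

The closest earlier result without independence is the theorem of Brown and Rodriguez Hertz \cite{BRH} on skew products of surface diffeomorphisms. For $d=2$ it essentially contains the non-atomic part of the classification. To our knowledge the classification for $d\ge3$ is new, and so is the pointwise statement in every dimension.

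Several ingredients adapt known ideas. These are the drift functions of Eskin and Margulis \cite{EM}, the stretching of nearby pairs in \cite{BQ1,BRH}, the count of large Fourier coefficients in \cite{BFLM}, and Breiman's martingale argument \cite{Br}. We also use the growth of dimension under self-convolution, as in Lindenstrauss, Meiri and Peres \cite{LMP}, Hochman \cite{Ho} and Khalil \cite{Kh}. The proof quotes no measure classification and no sum-product theorem.

Section \ref{sec:prel} fixes the notation and states a small ball estimate, proved in the appendix. Section \ref{sec:main} proves Theorem B. Section \ref{sec:ex} deduces Theorem A, applies it to continued fractions, and gives examples in higher dimension.

\tableofcontents

\section{Preliminaries}\label{sec:prel}

\subsection{Stationary products}

\textbf{Notations.} We extend the sequence to a two-sided one and work on $\Omega=GL(d,\ZZ)^{\ZZ}$, with coordinates $A_n$, shift $\theta$, and an ergodic invariant probability $\PP$ such that $\EE\log\|A_1\|<\infty$. Put
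\[
\cF_n=\sigma(A_k:k\le n),\qquad \cF^+=\sigma(A_k:k\ge1).
\]
Conditional probabilities are taken in regular versions. Norms and distances are Euclidean, so that $1\le\|A^{-1}\|\le\|A\|^{d-1}$ for $A\in GL(d,\ZZ)$. We write $e(t)=e^{2\pi it}$ and $\hat\nu(v)=\int e(\langle v,z\rangle)\,d\nu(z)$. For $n\ge1$ let
\[
W_n=A_n\cdots A_1,\qquad W_0=I,\qquad W_{-n}=(A_0\cdots A_{1-n})^{-1}.
\]

The Lyapunov exponents $\lambda=\lambda_1\ge\lambda_2\ge\dots\ge\lambda_d$ have sum zero, and $\frac1n\log\|W_n\|\to\lambda$ almost surely and in $L^1$. The sequence is \emph{proximal} if $\lambda_1>\lambda_2$. In that case $\lambda>0$, and the theorem of Oseledets gives a splitting $\RR^d=\RR u(\omega)\oplus H(\omega)$. The unit vector $u$ is $\cF_0$-measurable and the hyperplane $H$ is $\cF^+$-measurable. With $\kappa_n=|W_nu|$, almost surely,
\begin{equation}\label{eq:osel}
\begin{gathered}
W_nu=\pm\kappa_n\,u\circ\theta^n,\qquad W_nH=H\circ\theta^n,\\
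\lim_{|n|\to\infty}\tfrac1n\log\kappa_n=\lambda,\qquad
\lim_{n\to+\infty}\tfrac1n\log\|W_n|_H\|=\lambda_2 .
\end{gathered}
\end{equation}

The \emph{reversed sequence} is $\tilde A_n=A_{1-n}^t$, with products $\tilde W_n$. It is stationary and ergodic and has the same exponents. Its past is $\cF^+$, and the hyperplane which plays the role of $H$ for it is $u^\perp$.

\begin{defi}\label{def:irr}
A proximal sequence is \emph{irreducible} if no $\cF_0$-measurable unit vector lies almost surely in $H$, and no $\cF^+$-measurable unit vector lies almost surely in $u^\perp$.
\end{defi}

This property is preserved by reversal. Let $T(\omega,z)=(\theta\omega,A_1z)$ be the skew product on $\Omega\times\TT^d$.

\begin{defi}
A probability $m$ on $\Omega\times\TT^d$ is \emph{adapted} if it is $T$-invariant, has marginal $\PP$, and has $\cF_0$-measurable fibre measures $\omega\mapsto m_\omega$.
\end{defi}

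Invariance means that $m_{\theta\omega}=A_1m_\omega$. Suppose that $m,m'$ are adapted and that, given $\omega$, the points $z,z'$ are independent with laws $m_\omega,m'_\omega$. Then the law of $(\omega,z-z')$ is adapted.

\subsection{A small ball estimate}

The next lemma says that a variable which keeps some variance at most scales has self-convolutions of almost full dimension.

\begin{lem}\label{lem:ball}
Let $0<\eps<1/4$ and $0<\sigma<1$. There is $B_0$ such that the following holds for $B\ge B_0$ and $k=\lceil B^2\rceil$.

Let $\tau$ be a real random variable, $(\cH_i)_{0\le i\le N}$ a filtration with $\cH_0$ trivial, and $\rho_0\ge\dots\ge\rho_N>0$ numbers such that $|\tau-\EE(\tau|\cH_i)|\le\rho_i$. Call an index $i<N$ \emph{good} if
\[
\rho_{i+1}\le\rho_i/B\qquad\text{and}\qquad \Var(\tau|\cH_i)\ge\sigma^2\rho_i^2 .
\]
Let $\cE$ be an event on which at most $\eps N$ indices are not good. Take $2k$ independent copies $(\tau_j,\cE_j)$, and put $Z=\tau_1+\dots+\tau_k-\tau_{k+1}-\dots-\tau_{2k}$. Then
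\[
\PP\big(\cE_1\cap\dots\cap\cE_{2k}\cap\{|Z|\le\rho_N\}\big)\le e^{3\sqrt k}B^{-(1-4\eps)N}.
\]
\end{lem}

\section{Proximal and irreducible products}\label{sec:main}

Throughout this section the sequence is proximal and irreducible.

\subsection{Growth of vectors}

\begin{lem}\label{lem:zero}
Let $\psi_\beta=\sup_{|v|=1}\PP(\dist(v,H)\le\beta\,|\,\cF_0)$. Then $\psi_\beta\to0$ almost surely as $\beta\to0$. In particular, each fixed $v\ne0$ satisfies $v\notin H$ and $|W_nv|\to\infty$ almost surely.
\end{lem}

\begin{proof}
The function $v\mapsto\PP(v\in H|\cF_0)$ is upper semicontinuous on the sphere. It attains its maximum $p(\omega)$ at an $\cF_0$-measurable point $v(\omega)$. By compactness of the sphere, $\psi_\beta$ decreases to $p$.

Suppose that $p$ is not almost surely zero. Then $E=\{v\in H\}$ has positive probability. Since $E=\{W_nv\in H\circ\theta^n\}$ and $W_nv$ is $\cF_n$-measurable, we have $\PP(E|\cF_n)\le p\circ\theta^n$. By martingale convergence, $p\circ\theta^n\to1$ on $E$. The ergodic theorem then gives $\EE p=1$. Thus $v\in H$ almost surely, contrary to irreducibility.
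\end{proof}

For independent matrices one would now show that a negative power of the norm contracts on average. Here it does so up to a random factor $e^{g}$, which does not depend on the vector.

\begin{lem}\label{lem:block}
Let $0<\chi<\lambda$. There are an integer $\ell$, a constant $C$ and an integrable $\cF_\ell$-measurable function $g$ with $\EE g<-\chi$ such that, almost surely, for all $v\ne0$,
\begin{equation}\label{eq:block}
\EE\big(e^{-g}|W_\ell v|^{-1/\ell}\,\big|\,\cF_0\big)\le|v|^{-1/\ell},
\qquad e^{-g}\|W_\ell\|^{d/\ell}\le C .
\end{equation}
\end{lem}

\begin{proof}
Fix $\chi<\chi'<\lambda$ and put $q_\ell=\sup_{|v|=1}\PP(|W_\ell v|<e^{\chi'\ell}\,|\,\cF_0)$. A unit vector with $\dist(v,H)>\beta$ can be written $v=\alpha u+w$, with $w\in H$, $|\alpha|>\beta$ and $|w|\le1+|\alpha|$. By \eqref{eq:osel}, all such vectors satisfy $|W_\ell v|\ge e^{\chi'\ell}$ once $\ell\ge\ell_0(\omega,\beta)$. Hence $\limsup_\ell q_\ell\le\psi_\beta$ for every $\beta$, and $q_\ell\to0$ almost surely.

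Put $b=(\frac1\ell\log\|W_\ell\|-2\lambda)^+$. Then $\EE b\to0$ and $e^{-db}\|W_\ell\|^{d/\ell}\le e^{2d\lambda}$. For a unit vector $v$ we have $|W_\ell v|^{-1}\le\|W_\ell\|^d$, so
\[
\EE\big(e^{-db}|W_\ell v|^{-1/\ell}\,\big|\,\cF_0\big)\le e^{-\chi'}+e^{2d\lambda}q_\ell .
\]
The function $g=db+\log(e^{-\chi'}+e^{2d\lambda}q_\ell)$ therefore satisfies \eqref{eq:block}. Its mean tends to $-\chi'$ as $\ell\to\infty$.
\end{proof}

\begin{coro}\label{cor:LD}
Let $\chi<\lambda$. There are $c>0$ and events $\Gamma_n$, which almost surely hold for all large $n$, such that for $n$ large and every unit vector $v$,
\[
\PP\big(\Gamma_n\cap\{|W_nv|\le e^{\chi n}\}\,\big|\,\cF_0\big)\le e^{-cn}.
\]
\end{coro}

\begin{proof}
Apply Lemma \ref{lem:block} with some $\chi_1$ such that $\max(\chi,0)<\chi_1<\lambda$. Put $\eps=(\chi_1-\chi)/(6\ell)$ and $k=\lfloor n/\ell\rfloor-1$. For $0\le j<\ell$ let $G_j=\sum_{i<k}g\circ\theta^{j+i\ell}$. Define
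\[
\Gamma_n=\Big\{\min_jG_j\le-\chi_1k,\quad \max_{1\le i\le n}\|A_i^{-1}\|\le e^{\eps n}\Big\}.
\]
Since $\sum_jG_j$ is an ergodic sum of $g$, almost surely $\Gamma_n$ holds for all large $n$.

By iteration of \eqref{eq:block}, the variable
\[
M_j=e^{-G_j}\big(|W_{j+k\ell}v|/|W_jv|\big)^{-1/\ell}
\]
has conditional expectation at most $1$ given $\cF_0$. On $\Gamma_n\cap\{|W_nv|\le e^{\chi n}\}$ we have $|W_jv|\ge e^{-\ell\eps n}$ and $|W_{j+k\ell}v|\le e^{\chi n+2\ell\eps n}$. Hence, for some $j$,
\[
M_j\ge\exp(\chi_1k-\chi n/\ell-3\eps n)\ge\exp(3\eps n-2\chi_1).
\]
Markov's inequality, summed over the $\ell$ values of $j$, ends the proof.
\end{proof}

\subsection{Separation of frequencies}

The projections of integer frequencies on $u$ are polynomially separated, and a given frequency has exponentially many likely images.

\begin{prop}\label{prop:freq}
(i) There is $D\ge1$ such that, almost surely, $\langle b,u\rangle\ne0$ for all $b\in\ZZ^d\setminus\{0\}$, and $|\langle b,u\rangle|\ge|b|^{-D}$ for all but finitely many of them.

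(ii) Let $a\in\ZZ^d\setminus\{0\}$. There are $c>0$ and events $\Gamma'_n$ with $\PP(\Gamma_n')\to1$ such that, for $n$ large and all $v\in\ZZ^d$,
\[
\PP\big(\Gamma'_n\cap\{W_n^ta=v\}\,\big|\,\cF_0\big)\le e^{-cn}.
\]
\end{prop}

\begin{proof}
Fix $\lambda_2<\chi<\lambda$.

(i) The first assertion is Lemma \ref{lem:zero} for the reversed sequence. For a unit vector $y$,
\[
|\tilde W_ny|\le|\langle y,u\rangle|\,\|\tilde W_n\|+\|\tilde W_n|_{u^\perp}\| .
\]
So almost surely, for $n$ large, $|\langle y,u\rangle|\le e^{-(\lambda-\lambda_2)n}$ implies $|\tilde W_ny|\le e^{\chi n}$. Apply Corollary \ref{cor:LD} to the reversed sequence and to the $O(e^{cn/2})$ vectors $y=b/|b|$ with $0<|b|\le e^{cn/(2d)}$. By the Borel--Cantelli lemma, for $n$ large all these $b$ satisfy $|\langle b,u\rangle|\ge e^{-(\lambda-\lambda_2)n}$. For a given large $b$, take the least admissible $n$.

(ii) Choose a unit vector $y\perp v$ and write $y=\alpha u+w$, with $w\in H$. Then $|w|\le C(\omega)$, where $C(\omega)$ is the norm of the projection on $H$ along $u$. If $W_n^ta=v$, then $\langle a,W_ny\rangle=0$, so that
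\[
|\alpha|\kappa_n|\langle a,u\circ\theta^n\rangle|=|\langle a,W_nw\rangle| .
\]
It follows that
\[
|W_ny|\le C(\omega)\,\|W_n|_H\|\Big(1+\frac{|a|}{|\langle a,u\circ\theta^n\rangle|}\Big).
\]
The right side does not depend on $v$. By \eqref{eq:osel}, (i) and stationarity, it is at most $e^{\chi n}$ on an event of probability tending to $1$. Intersect this event with $\Gamma_n$ and apply Corollary \ref{cor:LD} to $y$.
\end{proof}

\subsection{Repulsion and finite sets}

\begin{prop}\label{prop:rep}
There are $\delta>0$ and a measurable function $\Psi\ge0$ on $\Omega$, not almost surely zero, with the following properties.

(i) If $m$ is adapted and gives no mass to $\{z=0\}$, then
\[
\int\Psi(\omega)\dist(z,0)^{-\delta}\,dm\le1 .
\]

(ii) If $\zeta$ is an $\cF_0$-measurable point of $\TT^d\setminus\{0\}$, then almost surely the upper density of $\{n\ge0:\dist(W_n\zeta,0)<r\}$ tends to $0$ as $r\to0$.
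\end{prop}

\begin{proof}
Take $\ell$ and $g$ from Lemma \ref{lem:block}, so that $\EE g<0$. Put $\delta=1/\ell$ and $V(z)=\dist(z,0)^{-\delta}$. Let $v$ be a shortest lift of $z\ne0$. If $\|W_\ell\||v|\le1/2$, then $\dist(W_\ell z,0)=|W_\ell v|$. Otherwise $\dist(W_\ell z,0)\ge|v|/\|W_\ell^{-1}\|\ge\frac12\|W_\ell\|^{-d}$. So \eqref{eq:block} gives a constant $C>0$ with
\[
\EE\big(e^{-g}V(W_\ell z)\,\big|\,\cF_0\big)\le V(z)+C .
\]
To absorb $g$, introduce the $\cF_0$-measurable function
\[
R=C\sum_{k\ge1}\exp\Big(\sum_{i=1}^kg\circ\theta^{-i\ell}\Big),
\qquad\text{which satisfies}\qquad R\circ\theta^\ell=e^g(R+C).
\]
The set $\Omega_0=\{R<\infty\}$ is $\theta^\ell$-invariant. It has positive probability, by the ergodic theorem for $\theta^{-\ell}$. Hence the sets $\theta^{-j}\Omega_0$, $0\le j<\ell$, cover $\Omega$ up to a null set. On $\Omega_0$ put $U(\omega,z)=V(z)/R(\omega)$ and $\gamma=C/(R+C)\in(0,1)$. Then
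\begin{equation}\label{eq:drift}
\EE\big(U(\theta^\ell\omega,W_\ell z)\,\big|\,\cF_0\big)\le\frac{V(z)+C}{R+C}\le(1-\gamma)U(\omega,z)+1 .
\end{equation}

(i) Under $m$, the point $z$ and the future are conditionally independent given $\cF_0$. Invariance under $T^\ell$, \eqref{eq:drift} and concavity give, for every $M>0$,
\[
\int_{\Omega_0\times\TT^d}\big[\min(U,M)-\min(U-\gamma U+1,M)\big]\,dm\le0 .
\]
The integrand is at least $-1$ and tends to $\gamma U-1$ as $M\to\infty$. Fatou's lemma yields (i) with $\Psi=1_{\Omega_0}\gamma/R$.

(ii) Fix $0\le j<\ell$ and work on the event $\{\theta^j\omega\in\Omega_0\}\in\cF_j$. Let $U_k,V_k,R_k,\gamma_k$ be the values of $U,V,R,\gamma$ at $T^{j+k\ell}(\omega,\zeta)$. For $M\ge1$, by \eqref{eq:drift}, the products
\[
\prod_{k<N}\frac{M+U_{k+1}}{M+1+(1-\gamma_k)U_k}
\]
form a positive supermartingale. They are therefore almost surely bounded. We have
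\[
\log\frac{M+U_k}{M+1+(1-\gamma_k)U_k}\ge\frac{\gamma_kU_k-1}{M+U_k}\ge\frac{\gamma_k}2\,1_{\{U_k\ge M\}}-\frac1M .
\]
Taking logarithms in the product and using $M+U_N\ge1$, we obtain
\[
\limsup_N\frac1N\sum_{k<N}\gamma_k1_{\{U_k\ge M\}}\le\frac2M .
\]
Now $V_k\ge M^2$ implies one of three things: $R_k>M$; or $\gamma_k<M^{-1/2}$; or both $U_k\ge M$ and $\gamma_k\ge M^{-1/2}$. The densities of the first two sets of indices tend to $0$ as $M\to\infty$, by the ergodic theorem. The third has upper density at most $2M^{-1/2}$.

This proves (ii) along the times $j+k\ell$. Between two such times, the distance to $0$ decreases at most by the product of $\ell$ consecutive norms $\|A_i^{-1}\|$. The density of the times at which this product exceeds $M$ also tends to $0$.
\end{proof}

Suppose that $m$ is adapted with non-atomic fibres. Applying (i) to the difference of two independent points, we get
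\begin{equation}\label{eq:energy}
\iint\dist(z,z')^{-\delta}\,dm_\omega(z)\,dm_\omega(z')<\infty
\end{equation}
for almost every $\omega$ with $\Psi(\omega)>0$. This property is $\theta$-invariant, so it holds almost surely.

We turn to atoms. A \emph{predictable set} is an $\cF_0$-measurable map $Y$ from $\Omega$ to the nonempty finite subsets of $\TT^d$ such that $A_1Y(\omega)=Y(\theta\omega)$. Maps which agree almost surely are identified. The cardinality of $Y$ is constant, by ergodicity. We call $Y$ \emph{minimal} if it contains no other predictable set. Intersections and differences of predictable sets are predictable or empty. So distinct minimal sets are disjoint, and every predictable set is a finite union of minimal ones.

\begin{lem}\label{lem:finite}
(i) There are at most countably many minimal predictable sets.

(ii) If $Y$ is predictable and $x$ is irrational, then $\PP(x\in Y)=0$.
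\end{lem}

\begin{proof}
(i) Let $Y\ne Y'$ be minimal, both of cardinality $k$. Their uniform measures are adapted. Let $d_H$ denote the Hausdorff distance. Proposition \ref{prop:rep}(i), applied to the difference, gives
\[
\EE\big(\Psi\,d_H(Y,Y')^{-\delta}\big)\le k^2 .
\]
By Fatou's lemma, $Y$ is not a limit in probability of such sets $Y'$. The minimal sets of cardinality $k$ thus form a discrete subset of the space of random compact sets with the metric $\EE d_H$. This space is separable, so the subset is countable.

(ii) Suppose that $\PP(x\in Y)>0$. Then almost surely $x\in Y(\theta^n\omega)$ for infinitely many $n\ge0$. For these $n$, the point $W_n^{-1}x$ lies in the finite set $Y(\omega)$. So there is $n_0$ such that $W_nW_{n_0}^{-1}x=x$ for infinitely many $n$.

A matrix which fixes $x$ fixes each point of the closed subgroup generated by $x$. As $x$ is irrational, this subgroup has positive dimension. The matrix therefore fixes every vector tangent to it, in particular some $y\ne0$ which depends only on $x$. But by Lemma \ref{lem:zero} and stationarity, almost surely $|W_nW_{n_0}^{-1}y|\to\infty$ for every $n_0$. This is a contradiction.
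\end{proof}

\subsection{Non-atomic fibres}

\begin{prop}\label{prop:rigid}
The only adapted measure with non-atomic fibres is $\PP\otimes\Leb$.
\end{prop}

\begin{proof}
Let $m$ be such a measure. We show that it is spread along the direction $u$, deduce that its fibres have few large Fourier coefficients, and compare this with Proposition \ref{prop:freq}(ii).

\medskip
A) \emph{Conditioning on segments parallel to $u$.}

Fix $y\in\TT^d$. Let $Q(\omega)$ be the partition of $\TT^d$ into equal cubes of side $1/\lceil4\sqrt d\,\|A_0^{-1}\|\rceil$ which has a corner at $y$. Since $\log\|A_0^{-1}\|$ is integrable, the Borel--Cantelli lemma and Fubini's theorem allow us to choose $y$ so that, for $m$-almost every $(\omega,z)$,
\begin{equation}\label{eq:bdry}
\dist\big(W_{-j}z,\partial Q(\theta^{-j}\omega)\big)\ge e^{-\lambda j/2}\qquad\text{for all large }j .
\end{equation}
Let $Q_j(\omega,z)$ be the cube of $Q(\theta^j\omega)$ containing $W_jz$. Let $\bar z\in\RR^d$ be the position of $z$ relative to the lowest corner of $Q_0(\omega,z)$. Put $\tau=\langle\bar z,u\rangle$, so that $|\tau|\le1/4$.

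Let $\cG$ be the $\sigma$-algebra generated by $\omega$, by the $Q_j$ for $j\le0$, and by $\bar z-\tau u$. Each atom of $\cG$ is contained in a segment parallel to $u$, on which $\tau$ is a coordinate. Put $\cG_j=T^{-j}\cG$ and
\[
s^2=\Var_m(\tau|\cG).
\]

Suppose that two orbits over the same $\omega$ lie in the same cubes at times $j-1$ and $j$, with differences $\zeta_{j-1},\zeta_j\in\RR^d$. The vectors $\zeta_{j-1}$ and $A_j^{-1}\zeta_j$ have length at most $1/4$ and are congruent modulo $\ZZ^d$. They are therefore equal. It follows that the $\cG_j$ increase with $j$, and that for $j\ge0$ we have $\tau\circ T^j=\pm\kappa_j\tau+\text{constant}$ on each atom of $\cG_j$. Hence
\begin{equation}\label{eq:scale}
|\tau-\EE_m(\tau|\cG_j)|\le\min_{0\le i\le j}\kappa_i^{-1},\qquad
\Var_m(\tau|\cG_j)=\kappa_j^{-2}\,s^2\circ T^j .
\end{equation}

\medskip
B) \emph{The function $s$ is positive almost everywhere.}

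Suppose that $S=\{s=0\}$ has positive measure. By \eqref{eq:scale}, $S\subset T^{-1}S$ up to a null set, so $S$ is invariant. The measure $m_\omega$, the vector $u$ and the partitions used in $\cG$ depend only on the past. So $s$ can be taken to be a function of the past and of $z$. Consequently $m(\cdot|S)$ is again adapted, with non-atomic fibres. Within this step we call it $m$.

\smallskip
B1) There is an invariant Borel set $X$ of full measure such that
\begin{equation}\label{eq:once}
(\omega,z)\in X\ \text{ and }\ (\omega,z+tu(\omega))\in X\quad\Longrightarrow\quad t=0 .
\end{equation}
Indeed, the set where $\tau=\EE_m(\tau|\cG)$ has full measure and meets each atom of $\cG$ at most once. Let $X$ be an invariant subset of it, of full measure, on which \eqref{eq:osel} and \eqref{eq:bdry} hold. Take two points as in \eqref{eq:once}. For large $j$ we have $|t|\kappa_{-j}<e^{-\lambda j/2}$. Their images by $T^{-j}$ then lie in the same atom of $\cG$, with difference $tW_{-j}u$. This forces $t=0$.

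\smallskip
B2) We now find close pairs of points at a positive proportion of scales. Let $\cD_j$ be the partition of $\TT^d$ into dyadic cubes of side $2^{-j}$. Define a probability $\Pi_J$ as follows. Choose $j$ uniformly in $\{0,\dots,J-1\}$ and, independently, $(\omega,z)$ with law $m$. Then choose $z'$ according to $m_\omega$ conditioned on the cube of $\cD_j$ containing $z$. Given $j$, the pair $(\omega,z')$ also has law $m$. Let $\zeta\in\RR^d$ be the difference $z'-z$ within the cube.

By \eqref{eq:energy},
\[
\Ent(m_\omega,\cD_J)\ge-\log\sum_{P\in\cD_J}m_\omega(P)^2\ge\delta J\log2-C(\omega).
\]
Telescoping and Fatou's lemma give, for each fixed $M$,
\[
\liminf_J\frac1J\sum_{j<J}\EE\,\Ent(m_\omega,\cD_{j+M}|\cD_j)\ge\delta M\log2 .
\]
Consider a probability on a cube of $\cD_j$, and let $p$ be the probability that two independent samples are at least $2^{-j-M}$ apart. Some ball of radius $2^{-j-M}$ has mass at least $1-p$, and it meets at most $3^d$ cubes of $\cD_{j+M}$. The entropy of $\cD_{j+M}$ for this probability is thus at most $\log(2\cdot3^d)+p\,dM\log2$. For $M$ large we conclude that
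\[
\liminf_J\Pi_J\big(|\zeta|\ge2^{-j-M}\big)\ge c_0:=\delta/(2d).
\]

Write $\zeta=\alpha u+w$, with $w\in H$. Since $m$ is adapted, $\zeta$ is conditionally independent of the future given $\cF_0$. Hence
\[
\Pi_J\big(\zeta\ne0,\ \dist(\zeta,H)\le\beta|\zeta|\big)\le\EE\psi_\beta ,
\]
which tends to $0$ with $\beta$ by Lemma \ref{lem:zero}. Moreover $\dist(\zeta,H)\le|\alpha|$ and $|\alpha|+|w|\le C(\omega)2^{-j}$. So there is $\eta>0$ such that
\begin{equation}\label{eq:pairs}
\liminf_J\Pi_J\big(\eta\le2^j|\alpha|\le\eta^{-1},\ \ 2^j|w|\le\eta^{-1}\big)\ge c_0/2 .
\end{equation}

\smallskip
B3) We stretch these pairs to unit size. Let $n_j(\omega)$ be the largest $n\ge0$ with $\kappa_n\le2^j$. Then $n_j\sim j\log2/\lambda$. For $n=n_j$ we have
\[
\kappa_n\le2^j<\|A_{n+1}\|\kappa_n ,
\]
so a given $n$ equals $n_j$ for at most $1+\log_2\|A_{n+1}\|$ values of $j$. For a Borel set $\Lambda$, the ergodic theorem and Fatou's lemma therefore give
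\[
\limsup_J\Pi_J\big(T^{n_j}(\omega,z)\notin\Lambda\big)\le\frac{\log2}\lambda\int_{\Lambda^c}(1+\log_2\|A_1\|)\,dm .
\]
The same holds for $z'$. By Lusin's theorem, choose a compact $\Lambda\subset X$ on which $u$ is continuous and for which the right side is at most $c_0/8$. By compactness, $\|A_1\|\le C_1$ on $\Lambda$ for some $C_1$.

For $J$ large, with probability at least $c_0/8$, the event in \eqref{eq:pairs} occurs and both points are in $\Lambda$ at time $n=n_j$. In that case
\[
W_n\zeta=t\,u(\theta^n\omega)+W_nw,\qquad \frac{\eta}{C_1}\le|t|\le\frac1\eta,\qquad |W_nw|\le\frac{\|W_n|_H\|}{\eta\,\kappa_n}.
\]
The last quantity tends to $0$ in probability as $J\to\infty$, because $\lambda_2<\lambda$. By compactness, $\Lambda$ contains two points $(\omega,z)$ and $(\omega,z+tu(\omega))$ with $t\ne0$. This contradicts \eqref{eq:once}. Thus $s>0$ almost everywhere, and we return to the original measure $m$.

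\medskip
C) \emph{Fourier coefficients along the segments.}

Put $\Phi_\omega(t)=\int|\EE_m(e(t\tau)|\cG)|\,dm_\omega$. We claim the following, for $\alpha,\eps\in(0,1)$ and $K$ large enough.
\begin{quote}
Outside a set of $\omega$ of probability at most $\alpha$, every $1$-separated subset of $\{t\in[-K,K]:\Phi_\omega(t)\ge\alpha\}$ has at most $K^\eps$ elements.
\end{quote}

Let $\eps_1>0$ be small, and put $\eta=\eps_1\alpha^2/8$. By B), there is $\sigma\in(0,1)$ with $m(s<\sigma)\le\eta$. Let $B_0$ be given by Lemma \ref{lem:ball} for $\eps_1$ and $\sigma$. Choose $L$ so large that
\[
\PP\big(\kappa_L<e^{(\lambda-\eps_1)L}\big)\le\eta,\qquad
B:=\sigma e^{(\lambda-\eps_1)L}\ge\max\big(B_0,e^{(\lambda-2\eps_1)L}\big),
\]
and put $k=\lceil B^2\rceil$. Let $N$ be the least integer such that $K':=e^{(\lambda+\eps_1)NL}\ge K$.

On each atom of $\cG$ we apply Lemma \ref{lem:ball} to $\tau$, with $\cH_i=\cG_{iL}$ and $\rho_i=\min_{0\le i'\le i}\kappa_{i'L}^{-1}$. An index $i$ is good as soon as
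\begin{equation}\label{eq:good}
s\circ T^{iL}\ge\sigma\qquad\text{and}\qquad\kappa_L\circ\theta^{iL}\ge e^{(\lambda-\eps_1)L}.
\end{equation}
Indeed, \eqref{eq:scale} then gives $\rho_i^2\ge\Var(\tau|\cH_i)\ge\sigma^2\kappa_{iL}^{-2}\ge\sigma^2\rho_i^2$. It follows that
\[
\rho_{i+1}\le\kappa_{(i+1)L}^{-1}\le e^{-(\lambda-\eps_1)L}\kappa_{iL}^{-1}\le\rho_i/B .
\]

Let $\cE$ be the set where \eqref{eq:good} fails for at most $\eps_1N$ indices $i<N$. By invariance and Markov's inequality, $m(\cE^c)\le2\eta/\eps_1=\alpha^2/4$. So for $K$ large, outside a set of $\omega$ of probability at most $\alpha$,
\[
m_\omega(\cE^c)\le\alpha/2\qquad\text{and}\qquad\rho_N\ge1/K' .
\]
Fix such an $\omega$. The function $\varphi(t)=4t^{-2}\sin^2(\pi t/4)$ is at least $1$ on $[-2,2]$, and $\hat\varphi$ is bounded and supported in $[-1,1]$. On each atom of $\cG$, with the notation of Lemma \ref{lem:ball},
\begin{align*}
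\int_{-2K'}^{2K'}\big|\EE(1_\cE e(t\tau))\big|^{2k}dt
&\le\int_\RR\varphi(t/K')\,\EE\big(1_{\cE_1\cap\dots\cap\cE_{2k}}e(tZ)\big)\,dt\\
&\le CK'\,\PP\big(\cE_1\cap\dots\cap\cE_{2k}\cap\{|Z|\le1/K'\}\big)\\
&\le C'K'B^{-(1-4\eps_1)N}\le C'e^{(3+4\lambda)\eps_1NL}.
\end{align*}
Here $C'$ depends neither on $K$ nor on the atom.

Put $\Phi'(t)=\int|\EE_m(1_\cE e(t\tau)|\cG)|\,dm_\omega$. By Jensen's inequality, the integral of $(\Phi')^{2k}$ over $[-2K',2K']$ satisfies the same bound. The function $\Phi'$ is $2\pi$-Lipschitz, and $\Phi'\ge\Phi_\omega-\alpha/2$. So each $t$ with $\Phi_\omega(t)\ge\alpha$ gives an interval $[t,t+\alpha/(8\pi)]$ on which $\Phi'\ge\alpha/4$. For $1$-separated points these intervals are disjoint. Their number is therefore at most $C''K^{(3+4\lambda)\eps_1/\lambda}$. The claim follows if $\eps_1$ is small enough.

\medskip
D) \emph{Counting large Fourier coefficients.}

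Let $\Sigma_K(\omega)=\{v\in\ZZ^d:|v|\le K,\ |\hat m_\omega(v)|\ge\alpha\}$. This set is $\cF_0$-measurable. We show that, for all $\alpha,\eps\in(0,1)$,
\begin{equation}\label{eq:count}
\limsup_{K\to\infty}\PP\big(\#\Sigma_K>K^\eps\big)\le\alpha .
\end{equation}

Take $D$ from Proposition \ref{prop:freq}(i). Put $n=\lfloor2D\log K/\lambda\rfloor$, $\omega'=\theta^{-n}\omega$ and $\kappa=\kappa_n(\omega')$. With probability tending to $1$, we have $(2K)^D\le\kappa\le K^{3D}$, and $|\langle b,u(\omega)\rangle|\ge(2K)^{-D}$ for every integer vector $b$ with $0<|b|\le2K$. The numbers
\[
t_v=\kappa\langle v,u(\omega)\rangle,\qquad v\in\ZZ^d,\ |v|\le K,
\]
are then $1$-separated and bounded by $K^{4D}$.

We have $m_\omega=W_n(\omega')m_{\omega'}$. On each atom of $\cG$ over $\omega'$,
\[
\langle v,W_n(\omega')z\rangle=\pm t_v\tau+\text{constant}\pmod 1 .
\]
Hence $|\hat m_\omega(v)|\le\Phi_{\omega'}(t_v)$. Step C), with $K^{4D}$ and $\eps/(4D)$ in place of $K$ and $\eps$, gives \eqref{eq:count}.

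\medskip
E) \emph{Conclusion.}

Fix $a\in\ZZ^d\setminus\{0\}$, and take $c$ and $\Gamma'_n$ from Proposition \ref{prop:freq}(ii). Put $K=e^{2\lambda n}$ and choose $\eps\in(0,1)$ with $2\lambda\eps<c$. Since $\hat m_{\theta^n\omega}(a)=\hat m_\omega(W_n^ta)$, stationarity gives
\[
\PP\big(|\hat m_\omega(a)|\ge\alpha\big)\le\PP(|W_n^ta|>K)+\PP(W_n^ta\in\Sigma_K).
\]
The first term tends to $0$. As $\Sigma_K$ is $\cF_0$-measurable, the second is at most
\[
\PP(\#\Sigma_K>K^\eps)+\PP(\Omega\setminus\Gamma_n')+K^\eps e^{-cn}.
\]
Letting $n\to\infty$, we get $\PP(|\hat m_\omega(a)|\ge\alpha)\le\alpha$ for every $\alpha\in(0,1)$. So $\hat m_\omega(a)=0$ almost surely, for all $a\ne0$.
\end{proof}

\subsection{Classification and equidistribution}

\begin{thm}\label{thm:class}
Every adapted measure is a countable convex combination of $\PP\otimes\Leb$ and of the uniform measures on minimal predictable sets.
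\end{thm}

\begin{proof}
The atomic and non-atomic parts of $m_\omega$ are equivariant and $\cF_0$-measurable. Their masses are constant, by ergodicity. Proposition \ref{prop:rigid} identifies the non-atomic part. For $t>0$, the set $\{z:m_\omega(\{z\})\ge t\}$ is predictable or almost surely empty. So all atoms lie on minimal predictable sets, and on each of these the weight is constant by minimality.
\end{proof}

Theorem B is the projection to $\TT^d$ of the following statement.

\begin{thm}\label{thm:equi}
Let $x\in\TT^d$ be irrational. For almost every $\omega$, the measures
\[
\nu_N=\frac1N\sum_{n<N}\delta_{(\theta^n\omega,\,W_nx)}
\]
converge weakly to $\PP\otimes\Leb$.
\end{thm}

\begin{proof}
For almost every $\omega$, the marginals of $\nu_N$ on $\Omega$ converge to $\PP$. The sequence $(\nu_N)$ is then tight, and each limit point $m$ is $T$-invariant with marginal $\PP$.

Let $F:\Omega\to C(\TT^d)$ be bounded and measurable. Approximate it in $L^1(\PP;C(\TT^d))$ by bounded continuous maps, and apply the ergodic theorem to the errors. This shows that, outside a null set depending only on $F$, we have $\int F\,d\nu_N\to\int F\,dm$ along any subsequence for which $\nu_N\to m$. We shall use countably many maps $F$.

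\emph{Each limit point is adapted.} Let $\phi$ be the indicator of a cylinder in the coordinates $1,\dots,p$. Let $\phi'$ be the indicator of a cylinder in nonpositive coordinates, and let $f$ be a character of $\TT^d$. The bounded variables
\[
\big(\phi-\EE(\phi|\cF_0)\big)(\theta^n\omega)\ \phi'(\theta^n\omega)\ f(W_nx)
\]
are $\cF_{n+p}$-measurable and have conditional mean zero given $\cF_n$. Along each residue class modulo $p$ they are martingale differences, so their averages tend to $0$ almost surely. Thus
\[
\EE\big(\phi\,\phi'\,m_\omega(f)\big)=\EE\big(\EE(\phi|\cF_0)\,\phi'\,m_\omega(f)\big)=\EE\big(\phi\,\phi'\,\EE(m_\omega(f)|\cF_0)\big).
\]
As $\phi$ and $\phi'$ are arbitrary, $m_\omega(f)$ is $\cF_0$-measurable.

\emph{No limit point charges a predictable set.} Let $Y$ be minimal, and enumerate its points $y_1,\dots,y_k$ in an $\cF_0$-measurable way. By Lemma \ref{lem:finite}(ii), the points $x-y_i$ are almost surely nonzero. By equivariance,
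\[
\dist\big(W_nx,Y(\theta^n\omega)\big)=\min_i\dist\big(W_n(x-y_i),0\big).
\]
Put $F_r(\omega,z)=(1-\dist(z,Y(\omega))/r)^+$ for rational $r>0$. Proposition \ref{prop:rep}(ii), applied to each $x-y_i$, shows that almost surely
\[
\lim_{r\to0}\limsup_N\int F_r\,d\nu_N=0 .
\]
Hence every limit point gives mass zero to $\{(\omega,z):z\in Y(\omega)\}$. By Lemma \ref{lem:finite}(i), this holds almost surely for all minimal $Y$ at once.

By Theorem \ref{thm:class}, the only possible limit point is $\PP\otimes\Leb$.
\end{proof}

\section{Matrices in $GL(2,\ZZ)$, positive matrices}\label{sec:ex}

\subsection{Dimension two and entropy}

Theorem A follows from Theorem B and the next proposition.

\begin{prop}
Let $d=2$. The sequence is proximal and irreducible if and only if $h>0$.
\end{prop}

\begin{proof}
The series $\sum\|M\|^{-5}$ over $M\in GL(2,\ZZ)$ converges. By Gibbs' inequality, every random element $W$ of this group therefore satisfies
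\begin{equation}\label{eq:gibbs}
\Ent(W)\le C+5\,\EE\log\|W\| .
\end{equation}
In particular $\Ent(A_1)<\infty$, the limit $h$ exists by subadditivity, and $h\le5\lambda$.

Assume $h>0$. Then $\lambda>0>\lambda_2=-\lambda$, so the sequence is proximal. Suppose that an $\cF_0$-measurable unit vector $v$ lies almost surely in $H$. For $\eps>0$, the event
\[
E_n=\big\{\|W_n\|\le e^{(\lambda+\eps)n},\ |W_nv|\le e^{-(\lambda-\eps)n}\big\}
\]
has probability tending to $1$. On $E_n$, both rows of $W_n$ are primitive integer vectors in an $\cF_0$-measurable rectangle, centred at $0$, of area $4e^{2\eps n}$.

A centred rectangle of area $S$ contains at most $2+2S$ primitive vectors. Indeed, if they are not all collinear, those which are consecutive in angle form with $0$ non-overlapping triangles of area at least $1/2$. Off $E_n$ we use \eqref{eq:gibbs} and the uniform integrability of $\frac1n\log\|W_n\|$. We obtain
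\[
\Ent(W_n|\cF_0)\le4\eps n+C+5\,\EE\big(1_{E_n^c}\log\|W_n\|\big)=4\eps n+o(n).
\]
On the other hand, $W_n$ is a function of $A_1,\dots,A_n$, so
\[
\Ent(W_n)-\Ent(W_n|\cF_0)\le\Ent(A_1,\dots,A_n)-n\Ent(A_1|\cF_0)=o(n).
\]
Thus $h\le4\eps$ for every $\eps$, a contradiction. The reversed sequence has the same $h$, so the second half of Definition \ref{def:irr} holds as well.

Conversely, assume proximality and irreducibility. By Proposition \ref{prop:freq}(ii), $\PP(\Gamma_n'\cap\{W_n=M\})\le e^{-cn}$ for every matrix $M$. Hence $h\ge c$.
\end{proof}

\begin{coro}
Let $\mu$ be an ergodic invariant probability of positive entropy for the Gauss map, such that $\int\log a_1\,d\mu<\infty$, where $a_1$ is the first partial quotient. Let $q_n(\alpha)$ be the denominators of the convergents of $\alpha$. Then, for every irrational $t$, the sequence $(q_n(\alpha)t)_{n\ge1}$ is equidistributed modulo $1$ for $\mu$-almost every $\alpha$.
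\end{coro}

\begin{proof}
Take $A_n=\left(\begin{smallmatrix}a_n&1\\1&0\end{smallmatrix}\right)$ and $x=(t,0)$. The first coordinate of $W_nx$ is $q_nt$. The product $W_n$ determines $a_1,\dots,a_n$, so $h$ is the entropy of $\mu$.
\end{proof}

\subsection{Higher dimension}

Let the matrices be independent, with a law whose support generates a proximal and strongly irreducible semigroup. By results of Furstenberg and of Guivarc'h and Raugi \cite{GR}, the top exponent is simple, and $\PP(v\in H)=\PP(v\perp u)=0$ for each fixed $v\ne0$. Since the past and the future are independent, the sequence is irreducible.

Dependent examples are as follows. A sequence with values in a finite set $\cA$ has \emph{finite energy} if
\[
\PP(A_1=A\,|\,A_k,\ k\ne1)>0\quad\text{almost surely, for each }A\in\cA .
\]

\begin{prop}
Let $\cA\subset SL(d,\ZZ)$ be finite and generate a Zariski dense subgroup of $SL_d$. Every proximal sequence of finite energy with values in $\cA$ is irreducible.
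\end{prop}

\begin{proof}
Let $\cA^n$ be the set of products of $n$ elements of $\cA$. For $v\ne0$, let $E_n$ be the span of $\cA^nv$. We first show that $E_n=\RR^d$ for large $n$.

For $A\in\cA$ we have $AE_n\subset E_{n+1}$, with equality once the dimension has stabilised. For large $n$, the space $E_n$ is therefore invariant under the group $G$ generated by all $\gamma^{-1}\gamma'$ with $\gamma,\gamma'\in\cA^k$, $k\ge1$. Since $A^{-1}GA\subset G$ for $A\in\cA$, the Zariski closure of $G$ is normal in $SL_d$. It is not central, because the elements of $\cA$ are not all proportional. So it is $SL_d$, and $E_n=\RR^d$.

Suppose now that an $\cF_0$-measurable unit vector $v$ lies almost surely in $H$. Then $W_nv\in H\circ\theta^n$ almost surely. By finite energy, an almost sure relation remains almost sure when $A_1,\dots,A_n$ are replaced by prescribed elements of $\cA$. This replacement changes neither $v$ nor $H\circ\theta^n$. Hence $\cA^nv$ lies in a hyperplane for every $n$, a contradiction. The same argument applies to the reversed sequence.
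\end{proof}

If the matrices of $\cA$ have positive entries, every ergodic sequence in $\cA$ is proximal (see \cite{Ru}). For such a Zariski dense set, Theorem B therefore applies to every ergodic sequence of finite energy. For instance, start from an arbitrary ergodic sequence in $\cA$, and replace each term independently, with any fixed positive probability, by a uniformly chosen element of $\cA$.

\begin{rems}
1) Positive entropy of the sequence does not suffice in Theorem A; it is the products which must have positive entropy. Choose $A_n$ independently between $A$ and $A^2$, with $A$ hyperbolic. The orbit of an irrational point on the stable line of $A$ tends to $0$.

2) Stationarity cannot be dropped. Given $x$ and independent matrices $B_n$, choose signs successively so that the orbit of $x$ under $A_n=\pm B_n$ keeps its first coordinate in $[0,1/2]$. The two sequences have the same norms and the same projective action.

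3) The null set must depend on $x$. For $d=2$, the orbit of any point on the line $H(\omega)$ tends to $0$.

4) The method gives no rate of convergence, hence no central limit theorem for a fixed starting point. It does not treat a multiple top exponent, and it does not decide whether predictable sets always consist of rational points.
\end{rems}

\section{Appendix}

\textbf{Proof of Lemma \ref{lem:ball}.} We also write $\cH_i$ for the product filtration of the $2k$ copies. Put
\[
Y_i=\frac{\EE(Z|\cH_i)}{\rho_i\sqrt k},\qquad
\xi_i=\frac{\EE(Z|\cH_{i+1})-\EE(Z|\cH_i)}{\rho_i\sqrt k}.
\]
Then $Y_0=0$ and $Y_{i+1}=(\rho_i/\rho_{i+1})(Y_i+\xi_i)$.

1) Given $\cH_i$, the variable $\xi_i$ is a sum of $2k$ independent centred variables bounded by $k^{-1/2}$. By Hoeffding's lemma,
\begin{equation}\label{eq:hoeff}
\EE\big(e^{p|\xi_i|}\,\big|\,\cH_i\big)\le2e^{p^2}\qquad(p>0).
\end{equation}
Since $|Y_{i+1}|\ge|Y_i|-|\xi_i|$, we always have $\EE(e^{-|Y_{i+1}|}|\cH_i)\le2e\cdot e^{-|Y_i|}$.

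2) Call $i$ \emph{rich} if it is good for at least $k$ of the copies. This is an $\cH_i$-measurable event. For a copy for which $i$ is good, the martingale increment has conditional variance at least $\sigma^2\rho_i^2-\rho_{i+1}^2$. So at a rich index
\[
\Var(\xi_i|\cH_i)\ge\sigma^2-B^{-2}\ge\sigma^2/2
\]
if $B$ is large. By the Berry--Esseen theorem, the conditional probability that $\xi_i$ lies in a given interval of length $w$ is at most $C(w+k^{-1/2})/\sigma$. As $k\ge B^2$, this yields
\[
\EE\big(e^{-(B-1)|Y_i+\xi_i|}\,\big|\,\cH_i\big)\le\frac{C'}{\sigma B}.
\]
At a rich index we also have
\[
|Y_{i+1}|\ge B|Y_i+\xi_i|\ge(B-1)|Y_i+\xi_i|+|Y_i|-|\xi_i| .
\]
H\"older's inequality, with exponents $1/(1-\eps)$ and $1/\eps$, and \eqref{eq:hoeff} now give
\[
\EE\big(e^{-|Y_{i+1}|}\,\big|\,\cH_i\big)\le C_1B^{-(1-\eps)}e^{-|Y_i|},
\]
where $C_1\ge2e$ depends only on $\eps$ and $\sigma$.

3) Let $r_i$ be the number of rich indices less than $i$. By 1) and 2),
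\[
e^{-|Y_i|}\,C_1^{-i}\,B^{(1-\eps)r_i}
\]
is a supermartingale starting from $1$. On $\cE_1\cap\dots\cap\cE_{2k}$ there are at most $2k\eps N$ pairs formed by a copy and an index which is not good for it. Hence $r_N\ge(1-2\eps)N$. If $|Z|\le\rho_N$, then $|Y_N|\le(2k+1)/\sqrt k\le3\sqrt k$. By Markov's inequality, the probability to be estimated is at most
\[
e^{3\sqrt k}\,C_1^N\,B^{-(1-\eps)(1-2\eps)N}.
\]
This gives the lemma as soon as $B^\eps\ge C_1$. \qed

\end{document}
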